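# Quasiconformal coordinates from Sobolev frames

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heinonen–Sullivan and Heinonen–Keith used frames of flat 1-forms to construct branched covers and bi-Lipschitz charts on singular spaces. We prove the quasiconformal counterparts of their theorems, which solves a problem stated by Petit, Rajala and Wenger. On a metric $n$-manifold of controlled geometry, a frame $\rho$ of bounded distortion with $|d\rho|/|\rho|\in L^n$ is, up to a small pointwise relative error, the differential of a quasiregular map near each point where it does not vanish to infinite order. This gives necessary and sufficient conditions for the existence of quasisymmetric charts in every dimension $n\ge3$, and for the smoothability of a quasiconformal manifold. The exponent $n$ is sharp.

## 1. Introduction

In the 1990s, Sullivan [Su95] proposed to recognize Euclidean structures by means of Whitney's flat forms. Heinonen and Sullivan [HS02] carried this out for Ahlfors $n$-regular, linearly locally contractible homology $n$-manifolds $X\subset\mathbb R^N$. They showed that $n$ flat 1-forms whose wedge product is bounded from below on $X$ can be integrated to a branched cover of bounded length distortion. Heinonen and Keith [HKe11] proved that this cover is a bi-Lipschitz chart if the forms belong to $H^{1,2}$, and deduced a criterion for the smoothability of Lipschitz manifolds.

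Petit, Rajala and Wenger [PRW14] state the problem of finding such conditions for *quasiconformal* equivalence with $\mathbb R^n$. It was one motivation for their extension of Wolfe's theorem to Sobolev forms. In dimension two no forms are needed, by the theorem of Bonk and Kleiner [BK02]. Already in dimension three, regularity and contractibility do not suffice [Se96b].

The purpose of this paper is to solve that problem. We work on *admissible* spaces of dimension $n\ge3$, defined in Section 2.1. They include the oriented spaces of [HS02, HKe11]. They also include all Ahlfors $n$-regular, linearly locally contractible metric spaces homeomorphic to a closed oriented smooth $n$-manifold.

A *frame* on an open subset $\Omega$ of such a space is an $n$-tuple $\rho=(\rho_1,\dots,\rho_n)$ of 1-forms in $L^n_{\rm loc}$, with weak exterior derivatives, such that almost everywhere
$$|\rho|^n\le K\det\rho,\qquad |d\rho|\le a|\rho| \tag{1.1}$$
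for a constant $K$ and a function $a\in L^n_{\rm loc}$. The frame has *finite order* at $x$ if, for some $k$,
$$\limsup_{r\to0}r^{-k}\int_{B(x,r)}|\rho|^n>0.$$
No upper or lower bound on $|\rho|$ is assumed. Our main result is the following.

**Theorem 1.1.** *Let $\rho$ be a frame on an admissible space, of finite order at $x_0$. For every $\eta>0$ there are a neighborhood $U$ of $x_0$ and a discrete, open, quasiregular map $f:U\to\mathbb R^n$ such that*
$$|df-\rho|\le\eta|\rho|\quad\text{almost everywhere in }U.$$

Conversely, the differential of a non-constant quasiregular map on a connected open set is a frame of finite order everywhere, see Remark 3.6.

The branching of $f$ can be read from the frame. Let $d_\rho(x,y)$ be the supremum of $u(y)-u(x)$ over the continuous $u\in W^{1,n}_{\rm loc}(\Omega)$ which satisfy $|du(\xi)|\le|\rho(\xi)|$ for all tangent vectors $\xi$ at almost every point. With $\omega_n$ the volume of the unit ball, the *density* of $\rho$ at $x$ is
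$$\Theta(\rho,x)=\lim_{t\to0}\frac1{\omega_nt^n}\int_{\{d_\rho(x,\cdot)<t\}}\det\rho .$$

**Theorem 1.2.** *Let $X$ be admissible. At every point where a frame has finite order, its density exists and is a positive integer. A point $x_0\in X$ has a neighborhood quasisymmetrically homeomorphic to an open subset of $\mathbb R^n$ if and only if some frame has finite order and density less than $2$ at $x_0$.*

For the Sobolev classes $W_d^{q,p}$ of [PRW14] we obtain the next statement. The Heinonen–Sullivan theorem corresponds to $q=p=\infty$.

**Corollary 1.3.** *Let $X$ be admissible and $q,p\ge n$. Suppose that near every point there is an $n$-tuple of 1-forms with $\rho\in L^q$, $d\rho\in L^p$ and $1\le|\rho|^n\le K\det\rho$. Then every point has a neighborhood with a discrete, open, quasiregular map to $\mathbb R^n$. Moreover, $X$ has quasisymmetric charts outside a closed set of measure zero and topological dimension at most $n-2$.*

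Our next result excludes branching by a Sobolev condition. If $X\subset\mathbb R^N$, we regard $\rho(x)$ as an $n\times N$ matrix which vanishes on the normal space. We write $u\in H^{1,2}_\rho$ if, locally, there are Lipschitz functions $u_j$ such that $u_j\to u$ in $L^2(|\rho|^n)$ and $(du_j)$ is a Cauchy sequence in $L^2(|\rho|^{n-2})$.

**Theorem 1.4.** *Let $X\subset\mathbb R^N$ be admissible, and let $\rho$ be a frame of finite order at $x_0$. If $\rho/|\rho|\in H^{1,2}_\rho$ near $x_0$, then $\Theta(\rho,x_0)=1$. In particular, $X$ has a quasisymmetric chart at $x_0$.*

By Hölder's inequality, the hypothesis holds if $\rho/|\rho|\in W^{1,n}_{\rm loc}$. For flat forms with determinant bounded from below, the chart is bi-Lipschitz and we recover [HKe11, Theorem 1.2].

Frames, finite order and density are preserved by quasiconformal changes of coordinates, because these commute with $d$ on the forms in question [DS89]. They therefore make sense on quasiconformal manifolds. Adapting Sullivan's terminology, we define a *cotangent structure* to be a family of frames $\rho_\alpha$ of finite order everywhere, whose domains cover the manifold, such that $\rho_\alpha=g_{\alpha\beta}\rho_\beta$ with continuous invertible matrices $g_{\alpha\beta}$.

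**Theorem 1.5.** *A closed oriented quasiconformal manifold of dimension $n\ge3$ has a compatible smooth structure if and only if it has a cotangent structure whose densities are everywhere less than $2$. The density condition holds if, near each point, $\rho_\alpha/|\rho_\alpha|\in H^{1,2}_{\rho_\alpha}$ in some chart.*

Theorems 1.1, 1.2 and 1.4 fail if $a$ is only in weak $L^n$, see Section 6. We do not know whether a non-zero frame on a connected space automatically has finite order.

We outline the proof of Theorem 1.1. A Poincaré lemma gives on each ball a map $F$ such that $dF$ is close to $\rho$ in the mean. Such an estimate says nothing where $\rho$ is small. The main difficulty is therefore to show that $\rho$ cannot degenerate at smaller scales. We do this by following a topological degree from each scale to the next. Since the degree is an integer, the errors do not accumulate. It follows that $|\rho|^n$ is doubling and that the maps $F$ do not collapse continua. We then sum the increments of these maps along chains of points. An induction on the number of points shows that $|\rho|^n$ is a strong $A_\infty$ weight in the sense of David and Semmes [DaS90], and that the sums are almost independent of the chain. An infimum over chains defines $f$.

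The closest earlier work in the quasiconformal setting is that of Heinonen, Pankka and Rajala [HPR10], see also [PR11]. They introduced frames of bounded distortion in $\mathbb R^n$ and showed, under an asymptotic closedness condition, that blow-ups are differentials of quasiregular maps. Theorem 1.1 instead produces a map on the given space. Several of our tools have known models. The use of duality in Section 3.3 is inspired by Semmes [Se96a]. The logarithmic estimates of Section 3 are perturbed forms of those in proofs of Reshetnyak's theorem, see [OZ08]. Lemma 4.2 is a discrete relative of the inequality for closed curves in [BBM04], and its reduction to straight chains resembles the surgery in [HeS24]. Theorem 1.4 follows the strategy of [HKi00, HKe11].

Section 2 contains definitions and standard facts. Section 3 proves non-degeneracy, and Section 4 constructs the map. Section 5 studies its branching. The main theorems are deduced in Section 6.

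## 2. Preliminaries

### 2.1. Admissible spaces

Distances are written $|x-y|$. Integrals are taken with respect to $\mathcal H^n$ unless another measure is shown. For a ball $B$ we put $\|u\|_{s,B}=(\mathcal H^n(B)^{-1}\int_B|u|^s)^{1/s}$.

A separable, locally compact metric space $X$ is *admissible* if the following hold.

**(A1)** $X$ is an oriented integral homology $n$-manifold. Locally, with uniform constants, small balls satisfy $C^{-1}r^n\le\mathcal H^n(B(x,r))\le Cr^n$ and are contractible in $B(x,Cr)$.

**(A2)** $X$ is $n$-rectifiable and locally supports a weak 1-Poincaré inequality.

**(A3)** The approximate tangent spaces have a measurable orientation such that
$$\int_U\zeta(F)J_F=\int_{\mathbb R^n}\zeta(y)\deg(y,F,U)\,dy \tag{2.1}$$
whenever $U\Subset X$ is open, $F:\overline U\to\mathbb R^n$ is Lipschitz and $\zeta\in C_c(\mathbb R^n\setminus F(\partial U))$.

Here $J_F=\det dF$, and $\det\rho$ is the density of $\rho_1\wedge\dots\wedge\rho_n$ with respect to $\mathcal H^n$. The tangent spaces are normed spaces, and $|\rho|$ is the operator norm.

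Conditions (A2) and (A3) follow from (A1) in both cases mentioned in the introduction. For subsets of $\mathbb R^N$ see [HS02, Section 3] and [HKe11, Section 2], and for closed manifolds see [BMW23]. These papers orient the tangent spaces so that the sign of $J_F$ is the local degree at almost every point where $J_F\ne0$. Then (2.1) is the area formula.

Our arguments are local. All balls are taken in a sufficiently small neighborhood of a fixed point $x_0$. Unless stated otherwise, $C$ and $c$ denote positive constants which depend only on $n$, $K$ and the constants in (A1) and (A2) there.

We use two standard consequences of linear local contractibility, see [Se96a] and [BMW23, Section 2]. First, suppose that a map to $X$ on the vertices of a complex of dimension at most $n+1$ sends adjacent vertices to points at distance at most $t$. Then it has a continuous extension which sends simplices to sets of diameter at most $Ct$. Second, a continuous map which moves points of $X$ by at most $t$ is homotopic to the inclusion, with tracks of diameter at most $Ct$.

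### 2.2. Sobolev functions

For this subsection we refer to [Ch99, HaK00, HKo98, HKST15]. We write $W^{1,s}$ for the Newtonian Sobolev space. Its elements have approximate differentials, and $|du|$ is the minimal weak upper gradient of $u$. A continuous function in $W^{1,n}_{\rm loc}$ can locally be approximated by Lipschitz functions, uniformly and in norm. Hence (2.1) extends to continuous maps in $W^{1,n}_{\rm loc}$. Such a map is *quasiregular* if $|df|^n\le K'J_f$ for some constant $K'$.

There is $\lambda\ge2$ such that points $x\neq y$ can be joined by a curve in $B(x,\lambda|x-y|)$, and such that the following hold on every ball $B$ of radius $r$:
$$\|u-u_B\|_{n,B}\le Cr\|du\|_{n/2,\lambda B}, \tag{2.2}$$
$$|u(y)-u(z)|\le C(p)\,r\Big(\frac{|y-z|}r\Big)^{1-n/p}\|du\|_{p,\lambda B}\qquad(y,z\in B,\ p>n). \tag{2.3}$$
Moreover, if $u$ is continuous, $u\le0$ on $E_0$ and $u\ge1$ on $E_1$, where $E_0,E_1\subset B$ are continua of diameter at least $\tau r$, then
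$$\int_{\lambda B}|du|^n\ge c(\tau). \tag{2.4}$$

If $|u(x)-u(y)|\le|x-y|(h(x)+h(y))$ outside a null set, with $h\in L^s$ and $s>1$, then $u$ has a representative in $W^{1,s}_{\rm loc}$ with $|du|\le Ch$. The Riesz potential
$$Ig(x)=\int g(y)|x-y|^{1-n}\,d\mathcal H^n(y)$$
maps $L^{ns/(n+s)}$ to $L^s$ for $n/(n-1)<s<\infty$. Finally, rectifiability gives a countable family $\mathcal L$ of Lipschitz functions whose differentials are dense in almost every cotangent space.

### 2.3. Sobolev forms and cochains

A *Lipschitz $k$-form* is a finite sum of terms $u_0\,du_1\wedge\dots\wedge du_k$ with Lipschitz $u_i$. If $u_0$ has compact support in $U$, then the degree of $(u_0,\dots,u_{n-1})$ on $U$ vanishes off a hyperplane. Thus (2.1) gives Stokes' formula $\int d\beta=0$ for compactly supported Lipschitz $(n-1)$-forms. By approximation, continuous $u_i\in W^{1,n}_{\rm loc}$ are also allowed.

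A locally integrable 2-form $d\omega$ is the *weak exterior derivative* of a 1-form $\omega$ if $\int d\omega\wedge\gamma=\int\omega\wedge d\gamma$ for all compactly supported Lipschitz $(n-2)$-forms $\gamma$.

Such forms arise from the cochains of [RW13]. Consider an additive cochain on normal 1-currents, with upper norm $h\in L^n$ and upper gradient $g\in L^{n/2}$. Restrict it to the currents $\omega\mapsto\int\omega\wedge\beta$, where $\beta$ is a compactly supported Lipschitz $(n-1)$-form. The Hahn–Banach theorem represents this restriction by a 1-form $\omega$ with $|\omega|\le Ch$ and $|d\omega|\le Cg$.

## 3. Non-degeneracy of frames

Fix a frame $\rho$ near $x_0$. Put $w=|\rho|$, $\mu=w^n\mathcal H^n$, and
$$\delta(x,y)=\mu\big(B(x,|x-y|)\cup B(y,|x-y|)\big)^{1/n}.$$
In (3.7) we define an approximate integral $P(x,y)\in\mathbb R^n$ of $\rho$ from $x$ to $y$. This section proves the following result.

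**Theorem 3.1.** *Suppose that $\rho$ has finite order at $x_0$. Then, in a neighborhood of $x_0$, the measure $\mu$ is positive on balls and doubling. Moreover, there is $c>0$, depending also on $\rho$, such that*
$$\sup_{y\in E}|P(x,y)|\ge c\operatorname{diam}_\delta E \tag{3.1}$$
*for every continuum $E$ in this neighborhood and every $x\in E$.*

### 3.1. Auxiliary results

We begin with a Poincaré lemma. Its proof uses different methods and is given in Section 3.3. We increase $\lambda$ if necessary.

**Proposition 3.2.** *Let $\omega\in L^n_{\rm loc}$ be a 1-form with $d\omega\in L^{n/2}_{\rm loc}$. For every ball $B$ there is $F\in W^{1,n}(B)$ such that $|dF-\omega|\le C\,I(\chi_{\lambda B}|d\omega|)$ almost everywhere in $B$.*

Let $F\in W^{1,n}$ be any map to $\mathbb R^n$, and put $\theta=\rho-dF$. We have $|\det\rho-J_F|\le C|\theta|(w+|\theta|)^{n-1}$. Hence (1.1) and Young's inequality give
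$$c\,(w^n+|dF|^n)\le J_F+C|\theta|^n. \tag{3.2}$$
Multiply by $\varphi^n$, where $\varphi$ is a cutoff function, and apply Stokes' formula to the Jacobian. Young's inequality then gives, for every $b\in\mathbb R^n$,
$$\mu(B)\le C\|F-b\|_{n,2B}^n+C\int_{2B}|\theta|^n. \tag{3.3}$$

**Lemma 3.3.** *There are $p>n$ and $\Lambda\ge\lambda$ with the following property. Put*
$$m(B)=\mu(\Lambda B)^{1/n},\qquad\varepsilon(B)=\|a\|_{L^n(\Lambda B)}.$$
*Every ball $B$ of radius $r$ near $x_0$ has a continuous map $F_B\in W^{1,p}(\lambda B,\mathbb R^n)$ with*
$$r\|w\|_{p,\lambda B}\le Cm(B),\qquad r\|\rho-dF_B\|_{p,\lambda B}\le C\varepsilon(B)m(B). \tag{3.4}$$

*Proof.* Apply Proposition 3.2 to the components of $\rho$ on a ball $B'$. The bound for the Riesz potential and Hölder's inequality give
$$\|\theta\|_{L^s(B')}\le C(s)\|a\|_{L^n(\lambda B')}\|w\|_{L^s(\lambda B')},\qquad n\le s<\infty.$$
Take $s=n$ and $B'=2\lambda B$. By (3.3) and (2.2),
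$$\|w\|_{n,B}\le C\|w\|_{n/2,2\lambda^2B}+C\|a\|_{L^n(2\lambda^2B)}\|w\|_{n,2\lambda^2B}.$$
The coefficient of the last term is arbitrarily small near $x_0$. Gehring's lemma, in the form which allows such a term [Za05, Theorem 3.3], yields $p>n$ with $\|w\|_{p,B}\le C\|w\|_{n,2\lambda^2B}$. Now use the first estimate with $s=p$, and choose $\Lambda$ large. ∎

We may assume that $\varepsilon(B)\le1$. By (2.3),
$$|F_B(y)-F_B(z)|\le Cm(B)(|y-z|/r)^{1-n/p}\qquad(y,z\in B). \tag{3.5}$$
If $B'$ is centered in $B$ and has radius at most $r/2$, then $\lambda B'\subset\lambda B$ and $\Lambda B'\subset\Lambda B$. Hence (2.3) also gives
$$\operatorname{osc}_{B'}(F_B-F_{B'})\le C\varepsilon(B)m(B). \tag{3.6}$$
Define $P(x,x)=0$ and
$$P(x,y)=F_{B'}(y)-F_{B'}(x),\qquad B'=B(x,2|x-y|). \tag{3.7}$$
Then
$$|P(x,y)-F_B(y)+F_B(x)|\le C\varepsilon(B)m(B)\qquad(x\in B,\ |x-y|\le r/4). \tag{3.8}$$

To *normalize* a ball $B=B(x,r)$ with $m(B)>0$, we multiply the metric and $\rho$ by constants so that $r=m(B)=1$. We then write $F=F_B-F_B(x)$ and $\varepsilon=\varepsilon(B)$. The value of $\varepsilon(B)$ is unchanged by this scaling.

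**Lemma 3.4.** *Let $B=B(x,1)$ be normalized, let $|z-x|<r'<1$, and suppose that $|F(z)|\ge t_0>0$. If $\varepsilon$ is small in terms of $t_0$, then some curve in $\overline B(x,r')$ joins $z$ to the sphere $\{|\cdot-x|=r'\}$ and satisfies $|F|>|F(z)|/2$ at each of its points.*

*Proof.* Put $t=|F(z)|/2$. If there is no such curve, the component $V$ of $\{|F|>t\}$ containing $z$ lies in $B(x,r')$. Since $|F|=t$ on $\partial V$, the degree of $F$ on $V$ vanishes on $\{|y|>t\}$. Hence $\int_VJ_F=0$, and (3.2) gives $\int_V|dF|^n\le C\varepsilon^n$.

The function $u=(|F|-t)\chi_V$ vanishes outside $B$. The Poincaré inequality gives $\int u\le C\varepsilon$. On the other hand, $u$ has bounded Hölder norm by (2.3) and (3.4), and $u(z)\ge t_0/2$. This is impossible for small $\varepsilon$. ∎

Let $Q\ge1$ be an integer and $s>0$. A ball $B$ with center $x$ is *$(Q,s)$-normal* if $m(B)>0$ and there is an open set $U$ with $x\in U\Subset B$ such that
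$$|F_B-F_B(x)|\ge s\,m(B)\ \text{ on }\partial U,\qquad\deg(F_B(x),F_B,U)\le Q.$$

**Lemma 3.5.** *Let $B=B(x,1)$ be normalized and $(Q,s)$-normal. Let $E_0,E_1\subset B(x,r')$, $r'\le3$, be continua of diameter at least $\tau r'$, with $x\in E_0\subset B$. Suppose that $|F|\le t$ on $E_0$ and $|F|\ge T$ on $E_1\cap U$, where $t>\varepsilon$ and $T\le s$. Then*
$$T\le C(Q,\tau)\,t.$$
*Consequently, if $\varepsilon$ is small in terms of $Q,s,\tau$, then every continuum $E$ with $x\in E\subset B$ and $\operatorname{diam}E\ge\tau$ satisfies*
$$\max_E|F|\ge c(Q,\tau)\,s. \tag{3.9}$$

*Proof.* We may assume that $t<T$. Then $E_0\subset U$. For $t\le t'\le s$, (2.1) and (3.2) give
$$\int_{U\cap\{|F|<t'\}}|dF|^n\le C(Qt'^n+\varepsilon^n)\le CQt'^n.$$
Let $v=\min\{\log^+(|F|/t),\log(T/t)\}$ in $U$, and $v=\log(T/t)$ outside $U$. This is a continuous Sobolev function. Summing over dyadic ranges of $|F|$ gives $\int|dv|^n\le CQ(1+\log(T/t))$. By (2.4), the same integral is at least $c(\tau)\log^n(T/t)$. This bounds $T/t$.

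For (3.9), take $T=s$ and a curve $E_1\subset3B\setminus B$ of diameter at least $1$. ∎

### 3.2. Proof of the non-degeneracy theorem

*Proof of Theorem 3.1.*

**Step 1.** *There are $Q$, $s$ and arbitrarily small radii $r$ such that $B(x,r)$ is $(Q,s)$-normal for all $x$ in a neighborhood of $x_0$, which may depend on $r$.*

Put $\kappa=1/(10\lambda)$. There are $c_0>0$ and arbitrarily small balls $B$ centered at $x_0$ with $\mu(\kappa B)\ge c_0\mu(\Lambda B)>0$. Indeed, otherwise $\mu(B(x_0,r))$ would decay faster than every power of $r$. Normalize such a ball. We may take $\varepsilon$ as small as we wish while keeping $c_0$ fixed.

By (3.3), $\sup_{2\kappa B}|F|$ is bounded from below in terms of $c_0$. Lemma 3.4 gives a curve $E_1\subset4\kappa B$ of diameter at least $\kappa$ on which $|F|\ge c_1=c_1(c_0)$. By (3.5), $|F|\le R/e$ on $B$ for a constant $R$.

For $0<s<c_1$ and $|y|\le R/e$ put
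$$u(y)=\log\frac R{\max(|y|,s)},\qquad \sigma=\frac{u(y)^{1-n}}{\max(|y|,s)^n}\ \iota_y(dy_1\wedge\dots\wedge dy_n).$$
Then $d\sigma=k\,dy$, where $k=(n-1)u^{-n}|y|^{-n}$ for $|y|>s$ and $k=nu^{1-n}s^{-n}$ for $|y|\le s$. Since $u\ge1$,
$$|\sigma|\le k^{(n-1)/n},\qquad|\nabla\log u|^n\le k.$$
Let $\varphi$ be a cutoff function supported in $B$ and equal to $1$ on $\frac12B$. Stokes' formula applies to $\varphi^nF^*\sigma$ by mollification of $\sigma$, because $J_F=0$ almost everywhere on $\{|F|=s\}$. It gives
$$\int\varphi^nk(F)J_F\le C\int|d\varphi|\,\big(\varphi^nk(F)|dF|^n\big)^{(n-1)/n}.$$
By (3.2) and Young's inequality,
$$\int_{\frac12B}|d\log u(F)|^n\le C+C(s)\varepsilon^n.$$
Suppose that a curve in $\kappa\overline B$ joins $x_0$ to the sphere of radius $\kappa$, and that $|F|\le s$ on it. Then (2.4) on $4\kappa B$ gives
$$\big(\log\log(R/s)-\log\log(R/c_1)\big)^n\le C+C(s)\varepsilon^n.$$
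Choose first $s$ and then $\varepsilon$ so small that this is false. The component $U$ of $\{|F|<s\}$ containing $x_0$ then lies in $\kappa B$. Its degree is $(\omega_ns^n)^{-1}\int_UJ_F\le Cs^{-n}$.

Let $x\in U$ satisfy $|F(x)|<s/4$, and put $B'=B(x,1/2)$. For small $\varepsilon$, (3.6) gives $|F_{B'}-F_{B'}(x)-F|<s/2$ on $\overline U$. Also $0<m(B')\le1$. Thus $B'$ is $(Q,s/2)$-normal for any integer $Q\ge Cs^{-n}$.

**Step 2.** *For every $Q$ there is $s_Q>0$ with the following property. For every $s>0$ there are $\tau\in(0,1/2)$, $\varepsilon_0>0$ and $c_2>0$ such that, if $B$ is $(Q,s)$-normal and $\varepsilon(B)\le\varepsilon_0$, then $\tau B$ is $(Q,s_Q)$-normal and $m(\tau B)\ge c_2m(B)$.*

It is essential that $Q$ does not increase and that $s_Q$ is independent of $s$.

Normalize $B=B(x,1)$. By (3.5), we can choose $\tau=\tau(s)<1/(4\Lambda)$ so that $|F|<s$ on $4\Lambda\tau B$. Let $t$ be the infimum of $\max_E|F|$ over the curves $E\subset\overline B(x,\tau/2)$ which join $x$ to the sphere of radius $\tau/2$. By (3.9), $t\ge t_0=t_0(Q,s)>0$. We assume from now on that $\varepsilon$ is small in terms of $t_0$.

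Put $T=\sup_{2\Lambda\tau B}|F|$, so that $t\le T\le s$. Lemma 3.4 gives a curve in $4\Lambda\tau B$ of diameter at least $\Lambda\tau$ on which $|F|\ge T/3$. Apply Lemma 3.5 to this curve and to a curve which almost realizes $t$. Their diameters are at least $1/(8\Lambda)$ times the radius $4\Lambda\tau$. Therefore $T\le C(Q)t$, with a constant independent of $s$ and $\tau$. By (3.3) on $\Lambda\tau B$,
$$m(\tau B)\le C(T+\varepsilon)\le C(Q)t. \tag{3.10}$$

Let $F'=F_{\tau B}-F_{\tau B}(x)$. By (3.6), $|F'-F|\le C\varepsilon\le t/4$ on $\tau B$. Applying (3.5) to $F'$ gives $m(\tau B)\ge ct_0$.

Let $U'$ be the component of $\{|F|<t/2\}$ containing $x$. By the definition of $t$, it lies in $B(x,\tau/2)$. It also lies in the set $U$ from the definition of normality. On $\partial U'$ we have $|F'|\ge t/4\ge s_Qm(\tau B)$, where $s_Q$ comes from (3.10). Moreover, $\deg(0,F',U')=\deg(0,F,U')$. Finally, (2.1) and (3.2) give
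$$\big(\deg(0,F,U)-\deg(0,F,U')\big)\,\omega_n(t/2)^n=\int_{(U\setminus U')\cap\{|F|<t/2\}}J_F\ge-C\varepsilon^n.$$
For small $\varepsilon$, the difference of the degrees exceeds $-1$. It is an integer, so it is non-negative. Hence $\deg(0,F',U')\le Q$.

**Step 3.** Take $Q,s$ from Step 1, and decrease $s$ so that $s\le s_Q$. Choose a radius $r$ from Step 1 so small that $\varepsilon(B(x,r))\le\varepsilon_0$ for $x$ near $x_0$. By Step 2, all the balls $B_j=B(x,\tau^jr)$ are $(Q,s)$-normal, and $m(B_{j+1})\ge c_2m(B_j)$. This proves the doubling property.

Let $E$ be a small non-degenerate continuum near $x_0$, and let $x\in E$. Choose $j$ with $4\operatorname{diam}E\le\tau^jr<4\tau^{-1}\operatorname{diam}E$. By (3.9) and (3.8),
$$\sup_{y\in E}|P(x,y)|\ge\big(c(Q,\tau/4)s-C\varepsilon(B_j)\big)m(B_j).$$
Since $m(B_j)\ge\operatorname{diam}_\delta E$, we obtain (3.1) after shrinking the neighborhood. ∎

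**Remark 3.6.** If $d\rho=0$, we can take $\varepsilon=0$. Step 1 then works at any small scale, provided that $x_0\in\operatorname{spt}\mu$. Thus $\operatorname{spt}\mu$ is open and closed, and $\mu$ is locally doubling on it. In particular, the differential of a non-constant quasiregular map on a connected open set has finite order everywhere.

### 3.3. Proof of Proposition 3.2

We use Whitney's elementary forms [Wh57] as substitutes for points, paths and triangles in $X$.

Put $r_j=2^{-j}$, and let $V_j$ be a maximal $r_j$-separated set in a fixed neighborhood of $x_0$. Normalizing the functions $(2r_j-|\cdot-v|)^+$, $v\in V_j$, gives a partition of unity $\Psi_j$ by $C/r_j$-Lipschitz functions. For $i\le j$, let $\Psi_{i,j}$ consist of the non-zero products of one member from each of $\Psi_i,\dots,\Psi_j$.

For such a partition $\Psi=\{\psi_v\}=\Psi_{i,j}$, put $U_v=\{\psi_v>0\}$. Each $U_v$ has diameter at most $4r_j$, and each ball of radius $r_j$ lies in some $U_v$. Let $\mathcal N_{i,j}$ be the nerve of this cover. We also write $\Psi$ for the canonical map to the nerve. The *carrier* of a simplex $\sigma$ is $\bigcap_{v\in\sigma}U_v$. By excision, only the parts of the nerves near $x_0$ matter below.

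For a real alternating $k$-cochain $z$ on the nerve, put
$$W(z)=\sum_{v_0,\dots,v_k}z(v_0,\dots,v_k)\,\psi_{v_0}\,d\psi_{v_1}\wedge\dots\wedge d\psi_{v_k}.$$
Since $\sum\psi_v=1$, we have $dW(z)=W(dz)$, where $dz$ is the coboundary. Forgetting factors defines simplicial maps $\pi$ between the nerves, and $W(\pi^*z)=W(z)$. We identify $z$ with $\pi^*z$.

A cochain has *type $(x,j,M)$* if it is defined on $\mathcal N_{j-M,j+M}$, is bounded by $M$, and vanishes on every simplex whose carrier is not contained in $B(x,Mr_j)$. For a $k$-cochain of this type,
$$|W(z)|\le C(M)\,r_j^{-k}\chi_{B(x,Mr_j)}. \tag{3.11}$$

**Lemma 3.7.** *The following hold for $x$ near $x_0$ and large $j$.*

1. *There is an $n$-cocycle $z$ of type $(x,j,C)$ with $\int W(z)=1$.*
2. *Let $z$ be a $k$-cocycle of type $(x,j,M)$. Suppose that $k=n-1$, or that $k=n$ and $\int W(z)=0$. Then $z=db$ for a cochain $b$ of type $(x,j,C(M))$.*

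*Proof.* For an $n$-cocycle $z$ supported near $x_0$, let $\langle z\rangle$ be the value of $\Psi^*z\in H^n_c$ on the fundamental class. We first show that
$$\int W(z)=\langle z\rangle. \tag{3.12}$$
Neither side changes if $\Psi$ is replaced by a partition $\{\tilde\psi_v\}$ of continuous $W^{1,n}$ functions with $\{\tilde\psi_v>0\}\subset U_v$. Indeed, the two projections from the nerve of $\{\psi_v\tilde\psi_{v'}\}$ to the original nerve are contiguous. The two pullbacks of $z$ therefore differ by the coboundary of a compactly supported cochain, and Stokes' formula applies.

The Lipschitz map $\Psi$ omits an interior point of every simplex of dimension greater than $n$. Successive radial projections thus give a Lipschitz replacement of $\Psi$ with values in the $n$-skeleton. For this replacement, (3.12) is (2.1) applied to each $n$-simplex.

To prove (1), use linear local contractibility to map the $(n+1)$-skeleton of $\mathcal N_{j,j}$ to $X$. This map $q$ sends each vertex to the corresponding point of $V_j$, and each simplex to a set of diameter at most $Cr_j$. Its composition with the replacement of $\Psi$ is homotopic to the inclusion, with tracks of diameter at most $Cr_j$. Pulling back the generator of $H^n(X,X\setminus\{x\};\mathbb Z)$ by $q$ therefore gives an integer cocycle $z$, supported in $B(x,Cr_j)$, with $\langle z\rangle=1$.

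The number of simplices involved is bounded. Hence the lattice of integer cocycles with this support has a basis with bounded entries. Some basis element $z'$ has $\langle z'\rangle\in\mathbb Z\setminus\{0\}$, and $z'/\langle z'\rangle$ proves (1).

For (2), use Poincaré duality $H^k_c(V;\mathbb R)\cong H_{n-k}(V;\mathbb R)$ for open $V\subset X$, see [Br97, Chapter V]. Together with linear local contractibility and (3.12), it shows that $\Psi^*z$ vanishes in $H^k(X,X\setminus\overline B_1)$. Here $B_1=B(x,M_1r_j)$ and $M_1=C(M)\ge M$.

Let $\mathcal N=\mathcal N_{j-M,j+M}$ and $\mathcal N'=\mathcal N_{j-M,j+L}$, where $L$ is large in terms of $M$. As above, map the $(n+1)$-skeleton of $\mathcal N'$ to $X$ by a map $q$ for which the sets
$$E_\sigma=q(\sigma)\cup\bigcup_{v\in\sigma}U_v$$
have diameter at most $Cr_{j+L}$. Then $E_\sigma\subset U_{v_*}$ for some vertex $v_*$ of $\mathcal N$. The simplices of $\mathcal N$ whose carriers meet $E_\sigma$ form a cone with apex $v_*$. This cone contains both $\pi(\sigma)$ and $\Psi(q(\sigma))$, and it increases with $\sigma$. Hence $\pi$ and $\Psi\circ q$ are homotopic within these cones.

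Let $\mathcal N''\subset\mathcal N'$ consist of the simplices whose carriers are not contained in $2B_1$. For these, $E_\sigma$ misses $\overline B_1$, and $z$ vanishes on the corresponding cone. It follows that $\pi^*z=q^*\Psi^*z=0$ in $H^k(\mathcal N',\mathcal N'')$. Thus $db=z$ has a solution which vanishes on $\mathcal N''$. This is a linear system of bounded size with coefficients $0,\pm1$, so it has a solution bounded by $C(M)$. ∎

*Proof of Proposition 3.2.* Regard the sets $V_j$ as disjoint. For $v\in V_j$, choose $z_v$ by Lemma 3.7(1). Call $v\in V_j$ and $v'\in V_{j'}$ *neighbors* if $|j-j'|\le1$ and $|v-v'|\le10\max(r_j,r_{j'})$. For neighbors, Lemma 3.7(2) gives cochains $b_{vv'}=-b_{v'v}$ with $db_{vv'}=z_{v'}-z_v$. Put
$$R(v,v')=-\int\omega\wedge W(b_{vv'}).$$
If $v,v',v''$ are mutual neighbors, then $b_{vv'}+b_{v'v''}+b_{v''v}$ is an $(n-1)$-cocycle. Applying Lemma 3.7(2) to it, and using (3.11), we get
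$$|R(v,v')|\le Cr_j\|\omega\|_{1,B(v,Cr_j)},$$
$$|R(v,v')+R(v',v'')+R(v'',v)|\le Cr_j^2\|d\omega\|_{1,B(v,Cr_j)}. \tag{3.13}$$
Extend $R$ bilinearly to formal convex combinations of vertices.

Let $B$ have radius $r$, and choose $j_0$ with $2r\le r_{j_0}<4r$. For $x\in B$, let $\alpha_{j_0}(x)=v_0$ be one fixed vertex of $V_{j_0}$ within distance $r_{j_0}$ of the center of $B$. For $j>j_0$, let $\alpha_j(x)=\sum_{v\in V_j}\psi_v(x)\,v$. Define
$$F(x)=\sum_{j\ge j_0}R(\alpha_j(x),\alpha_{j+1}(x)). \tag{3.14}$$
The series converges absolutely almost everywhere. Its sum is bounded by $Cr\mathcal M_{Cr}\omega$, where $\mathcal M_t$ is the maximal operator over radii at most $t$.

Let $x,y\in B$ with $r_{k+1}<|x-y|\le r_k$, and put $D_j=R(\alpha_j(x),\alpha_j(y))$ for $j\le k$. For $j<k$, all vertices occurring in $\alpha_j$ or $\alpha_{j+1}$ at $x$ or $y$ are mutual neighbors. Fix one of them, $v_*$, and write
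$$R(v,v')=R(v_*,v')-R(v_*,v)+e(v,v').$$
Then $e$ is antisymmetric and is bounded by the right side of (3.13). The coefficients of $\alpha_j$ are $C/r_j$-Lipschitz, and $e(\alpha,\alpha)=0$. Therefore
$$\big|R(\alpha_j(y),\alpha_{j+1}(y))-R(\alpha_j(x),\alpha_{j+1}(x))-(D_{j+1}-D_j)\big|\le C|x-y|\,r_j\|d\omega\|_{1,B(x,Cr_j)}.$$
Sum over $j<k$ and use $D_{j_0}=0$. Estimate $D_k$ and the two tails of (3.14) by the bound for $R$. With $G=I(\chi_{\lambda B}|d\omega|)$ and $t=C|x-y|$, the result is
$$|F(y)-F(x)|\le C|x-y|\big(\mathcal M_t\omega(x)+\mathcal M_t\omega(y)+G(x)\big).$$
Thus $F\in W^{1,n}(B)$. Using this inequality on smaller and smaller balls gives $|dF|\le C(|\omega|+G)$.

The construction is linear in $\omega$. If $\omega=d\ell$ with $\ell$ Lipschitz, then $R(v,v')=\int\ell\,W(z_{v'})-\int\ell\,W(z_v)$. In that case (3.14) telescopes to $\ell$ minus a constant. Applying the last estimate to $\omega-d\ell$, we find
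$$|dF-d\ell|\le C(|\omega-d\ell|+G)$$
almost everywhere, simultaneously for all $\ell\in\mathcal L$. Hence $|dF-\omega|\le CG$. ∎

## 4. From frames to quasiregular maps

Assume that $\rho$ has finite order at $x_0$. From now on, constants may also depend on those in Theorem 3.1. Let $Z$ be a small ball centered at $x_0$, and put
$$Z'=30\lambda\Lambda Z,\qquad\nu=a^n\mathcal H^n|_{Z'},\qquad\varepsilon=\nu(Z')^{1/n}.$$
As $Z$ shrinks, $\varepsilon$ tends to zero while the constants stay fixed.

**Proposition 4.1.** *If $Z$ is small enough, then $\delta$ is comparable to a metric on $Z$. Moreover, there is a continuous $f\in W^{1,p}(Z,\mathbb R^n)$ such that*
$$|f(y)-f(x)-P(x,y)|\le C\varepsilon\,\delta(x,y),\qquad|df-\rho|\le C\varepsilon|\rho|. \tag{4.1}$$

Since $\mu$ is doubling, $\delta(x,z)\le C(\delta(x,y)+\delta(y,z))$. By (3.5), $|P|\le C\delta$. If $z_0,\dots,z_3\in3\lambda Z$ have mutual $\delta$-distances at most $h$, then
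$$|P(z_0,z_1)+P(z_1,z_2)+P(z_2,z_3)-P(z_0,z_3)|\le Ch\,\nu(\{\delta(z_0,\cdot)\le Ch\})^{1/n}. \tag{4.2}$$
To see this, apply (3.8) on the ball with center $z_0$ and radius $4\operatorname{diam}\{z_i\}$. Points may be repeated in (4.2).

A *chain* is a finite sequence $\gamma=(z_0,\dots,z_k)$. Put
$$P(\gamma)=\sum_iP(z_{i-1},z_i),\qquad L(\gamma)=\sum_i\delta(z_{i-1},z_i).$$

**Lemma 4.2.** *Let $S\subset Z$ carry a metric $d'$ with $d'\le\delta\le Hd'$. Then every chain in $S$ satisfies*
$$|P(\gamma)-P(z_0,z_k)|\le C(H)\,\varepsilon L(\gamma).$$

*Proof.* In this proof lengths are measured with $d'$, and consecutive repetitions of a point are deleted. Call a chain *straight* if each subchain $(z_i,\dots,z_j)$ has length at most $2d'(z_i,z_j)$.

Suppose first that $\gamma$ is straight and has length $l$. Let $s_i$ be the length of $(z_0,\dots,z_i)$. Starting from $[0,l]$, subdivide recursively as follows. Given $J=[s_i,s_j]$ with $j\ge i+2$, choose a step $[s_b,s_{b+1}]$ containing its midpoint. Continue with $[s_i,s_b]$ and $[s_{b+1},s_j]$, each of which has length at most $|J|/2$. By (4.2), replacing $P(z_i,z_j)$ by $P(z_i,z_b)+P(z_b,z_{b+1})+P(z_{b+1},z_j)$ causes an error of at most
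$$CH|J|\,\nu(S_J)^{1/n},\qquad S_J=\{\delta(z_i,\cdot)\le CH|J|\}.$$

The intervals with $h/2<|J|\le h$ have disjoint interiors, so there are at most $2l/h$ of them. If the sets $S_J$ of two such intervals meet, then straightness shows that their left endpoints are within $C(H)h$ of each other. These sets therefore have overlap at most $C(H)$. By Hölder's inequality, the total error at this scale is at most
$$C(H)\,\varepsilon h(l/h)^{1-1/n}.$$
Summing over $h=2^{-j}l$, $j\ge0$, gives $C(H)\varepsilon l$.

If $\gamma$ is not straight, choose a minimal subchain $(z_i,\dots,z_j)$ of length $l'>2d'(z_i,z_j)$. It has at least two steps, and it becomes straight when its last point is removed. By the first part and (4.2), replacing it by $(z_i,z_j)$ changes $P(\gamma)$ by at most $C(H)\varepsilon l'$. The replacement shortens $\gamma$ by at least $l'/2$ and reduces the number of steps. After finitely many replacements the chain is straight. The numbers $l'$ sum to at most twice the original length, which proves the lemma. ∎

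**Lemma 4.3.** *There is $H$ such that, if $Z$ is small enough, every chain in $Z$ satisfies $\delta(z_0,z_k)\le HL(\gamma)$.*

*Proof.* We choose $H\ge1$ below and argue by induction on $k$. The case $k=1$ is clear. Assume the statement for fewer than $k$ steps. The quasi-triangle inequality then gives it for $k$ steps, with $CH$ in place of $H$.

Let $S$ be the set of points of $\gamma$. Let $d'(x,y)$ be the least value of $L$ over chains in $S$ from $x$ to $y$. A shortest chain needs at most $k$ steps, so $d'\le\delta\le CHd'$. By Lemma 4.2 and $|P|\le C\delta$,
$$|P(z_0,z_i)|\le(C+C(H)\varepsilon)L(\gamma)\quad\text{for all }i.$$
Join $z_i$ to $z_{i+1}$ by a curve in $B(z_i,\lambda|z_i-z_{i+1}|)$, and let $E$ be the union of these curves. A point $y$ on the $i$-th curve satisfies $\delta(z_i,y)\le CL(\gamma)$. By (4.2), the last estimate therefore holds for every $y\in E$ in place of $z_i$. Now (3.1) gives
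$$\delta(z_0,z_k)\le(C_0+C(H)\varepsilon)L(\gamma),$$
where $C_0$ is independent of $H$, and both constants are independent of $k$. Take $H=C_0+1$, and then take $Z$ so small that $C(H)\varepsilon\le1$. ∎

*Proof of Proposition 4.1.* By Lemma 4.3, the infimum of $L$ over chains defines a metric comparable to $\delta$. Lemma 4.2 therefore applies to all chains in $Z$, with a fixed constant $C_1$. Define the components of $f$ by
$$f_i(x)=\inf\{P_i(\gamma)+C_1\varepsilon L(\gamma):\ \gamma\text{ is a chain in $Z$ from $x_0$ to $x$}\}.$$
This infimum is at least $P_i(x_0,x)$, so it is finite. Appending a point to a chain gives
$$f_i(y)\le f_i(x)+P_i(x,y)+C_1\varepsilon\delta(x,y).$$
By (4.2), $|P(x,y)+P(y,x)|\le C\varepsilon\delta(x,y)$. Interchanging $x$ and $y$ now proves the first inequality in (4.1).

In particular, $f$ is Lipschitz with respect to $\delta$. We have
$$\delta(x,y)\le C|x-y|\big(\mathcal M_{2|x-y|}w^n(x)\big)^{1/n},$$
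and $w\in L^p$ with $p>n$. Hence every $\delta$-Lipschitz function $u$ is continuous, belongs to $W^{1,p}$, and satisfies
$$|du|\le C\operatorname{Lip}_\delta(u)\,w. \tag{4.3}$$

Let $\ell\in\mathcal L^n$, and let $x$ be a Lebesgue point of $w^n$ and of $|\rho-d\ell|^p$. Apply (2.3) and (3.4) to $F_B-\ell$ on $B=B(x,2|x-y|)$. Since $\varepsilon(B)\to0$ as $y\to x$,
$$\limsup_{y\to x}\frac{|P(x,y)-\ell(y)+\ell(x)|}{|x-y|}\le C|\rho-d\ell|(x).$$
Thus $|df-d\ell|\le C\varepsilon w+C|\rho-d\ell|$ almost everywhere. The density of the differentials $d\ell$ gives the second inequality in (4.1). ∎

## 5. From quasiregular maps to coordinates

Let $f$ be the map of Proposition 4.1, with $\varepsilon$ small. By (4.1) and (3.1),
$$|f(x)-f(y)|\le C\delta(x,y),\qquad\operatorname{diam}f(E)\ge c\operatorname{diam}_\delta E \tag{5.1}$$
for all $x,y\in Z$ and all continua $E\subset Z$.

The doubling property and (3.4) show that $w^n$ is locally an $A_\infty$ weight. Thus a subset of a ball has small relative $\mu$-measure if and only if it has small relative $\mathcal H^n$-measure, see [ST89, Chapter I]. In particular, $w>0$ almost everywhere. By (4.1), $f$ is quasiregular and $J_f>0$ almost everywhere.

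### 5.1. The local index and the density

**Proposition 5.1.** *The map $f$ is discrete and open. It is quasisymmetric near every point at which its local index $i(x,f)$ is $1$. The remaining points form a closed set $B_f$ of measure zero and topological dimension at most $n-2$.*

*Proof.* By (2.1), $\deg(y,f,U)\ge1$ whenever $y\in f(U)\setminus f(\partial U)$. By (5.1), the fibers of $f$ contain no non-degenerate continua. Hence each $x$ has arbitrarily small neighborhoods $U$ with $f(x)\notin f(\partial U)$. Positivity of the degree shows that $f$ is open. Additivity shows that $y$ has at most $\deg(y,f,U)$ preimages in $U$. So $f$ is discrete, and it is injective near a point of index $1$.

Near such a point, apply (5.1) to preimages of segments. This gives $|f(y)-f(z)|\approx\delta(y,z)$. Since $\mu$ is doubling, and hence also reverse doubling by connectedness, $f$ is quasisymmetric there.

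Comparing (2.1) with the area formula shows that almost every value has only preimages of index $1$. Thus $f(B_f)$ has measure zero. Since $J_f>0$ almost everywhere, so does $B_f$. The dimension bound is the Chernavskii–Väisälä theorem for discrete open maps of homology manifolds, see [HR02]. ∎

**Proposition 5.2.** *Let $f$ be a discrete, open, quasiregular map near $x$, with $J_f>0$ almost everywhere. Suppose that $L^{-1}|\rho(\xi)|\le|df(\xi)|\le L|\rho(\xi)|$ for all tangent vectors at almost every point. Then the upper and lower limits in the definition of $\Theta(\rho,x)$ lie between $L^{-2n}i(x,f)$ and $L^{2n}i(x,f)$.*

*Proof.* Assume that $f(x)=0$. Choose a small neighborhood $U$ which $f$ maps properly onto a ball $B(0,t_0)$, with $\overline U\cap f^{-1}(0)=\{x\}$. For $t<t_0$, put $U_t=U\cap\{|f|<t\}$. By (2.1), $\int_{U_t}J_f=i(x,f)\omega_nt^n$. It therefore suffices to show that
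$$\{d_\rho(x,\cdot)<t/L\}\subset U_t\subset\{d_\rho(x,\cdot)<Lt\}.$$
For the first inclusion, use the function which equals $|f|/L$ in $U$ and $t_0/L$ outside $U$.

For the second, let $u$ be any function in the definition of $d_\rho$, with $u(x)=0$. Then $du=\sum b_j\,df_j$ with $|b|\le L$. Let $\zeta\ge0$ be smooth, with $\zeta(0)>0$ and support in a small ball $B(0,t_1)$. For $k>0$ and $|y|<t_0-t_1$, put
$$\Phi_k(y)=\int_Ue^{ku}\zeta(f-y)J_f.$$
Stokes' formula gives $\partial_j\Phi_k(y)=k\int_Ub_je^{ku}\zeta(f-y)J_f$. Hence $|\nabla\Phi_k|\le kL\Phi_k$, and so $\Phi_k(y)\le e^{kL|y|}\Phi_k(0)$. Taking $k$-th roots and letting $k\to\infty$, we obtain
$$\sup_{U\cap\{\zeta(f-y)>0\}}u\le L|y|+\sup_{U\cap\{\zeta(f)>0\}}u.$$
Letting $t_1\to0$ gives $u\le L|f|$ in $U$, as required. ∎

### 5.2. The Sobolev condition

We need the following version of the weighted Poincaré inequality of [DaS90].

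**Lemma 5.3.** *For Lipschitz functions $u$ and balls $B$ near $x_0$,*
$$\inf_{b\in\mathbb R}\frac1{\mu(B)}\int_B|u-b|\,d\mu\le C\Big(m(B)^{2-n}\int_{\lambda B}|du|^2w^{n-2}\Big)^{1/2}.$$

*Proof.* Put $m_j(x)=\mu(B(x,r_j))^{1/n}$. In Section 3.3, replace $\Psi_j$ by the normalized distance functions to the complements of the sets $U_v$, taken in a metric comparable to $\delta$. By (4.3) and doubling, the new functions have differentials bounded by $Cw/m_j$.

Keep the same cochains. The proof of (3.12) shows that the new forms still satisfy $\int W(z_v)=1$. In (3.11), the factor $r_j^{-k}$ is replaced by $(w/m_j)^k$. The series (3.14) for $\omega=du$ still telescopes. Hence, for a constant $b$ and all $x\in B$,
$$|u(x)-b|\le C\sum_{j\ge j_0}m_j(x)^{1-n}\int_{B(x,Cr_j)}|du|\,w^{n-1}.$$
By (3.4) and Hölder's inequality, $\sum_{j\ge j_0}\sup_Bm_j\le Cm(B)$. Fubini's theorem and doubling now give
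$$\int_B|u-b|\,d\mu\le Cm(B)\int_{\lambda B}|du|\,w^{n-1}.$$
The Cauchy–Schwarz inequality finishes the proof. ∎

**Proposition 5.4.** *Suppose that $X\subset\mathbb R^N$ and $A=\rho/|\rho|\in H^{1,2}_\rho$. If $Z$ is small enough, then $B_f=\emptyset$.*

*Proof.* Let $G$ be the limit in $L^2(w^{n-2})$ of $|dA_j|$, where the $A_j$ are Lipschitz approximations of $A$. Put $\sigma=G^2w^{n-2}\mathcal H^n$. Lemma 5.3 holds for $A$, with $\sigma(\lambda B)$ in place of the last integral. For $t>0$ let
$$S_t=\Big\{x\in Z:\ \limsup_{r\to0}\frac{\sigma(B(x,r))}{\mu(B(x,r))^{(n-2)/n}}>t\Big\},\qquad S=\bigcup_{t>0}S_t.$$
The $5r$-covering lemma gives $\mathcal H^{n-2}_\delta(S_t)\le Ct^{-1}\sigma(O)$ for every open $O\supset S_t$. In particular, this measure is finite, so $\mu(S_t)=0$ and $\sigma(S_t)=0$. The same estimate then gives $\mathcal H^{n-2}_\delta(S_t)=0$. By (5.1), $\mathcal H^{n-2}(f(S))=0$.

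A non-empty branch set of a discrete open map from a homology $n$-manifold to $\mathbb R^n$ has an image of positive $\mathcal H^{n-2}$-measure, see [Ri93, III.5.3] and [HKe11, Section 3.3]. It therefore suffices to show that $i(x,f)=1$ for $x\notin S$.

Translate $x$ to the origin, and normalize a sequence of balls $B$ which shrink to $x$. All limits below are taken along a subsequence. By Lemma 5.3 and the $A_\infty$ property, $A$ converges in measure on $\lambda B$ to a constant matrix $A_0$. The $n$ singular values of $A$ lie in $[c,1]$, and so do those of $A_0$. The tangent planes $(\ker A)^\perp$ therefore converge in measure to $(\ker A_0)^\perp$. By (2.3), the orthogonal projection of $B$ to $\ker A_0$ tends uniformly to zero.

Put $\ell=A_0|_X$. We have shown that
$$|\ell(y)-\ell(z)|\ge c|y-z|-o(1)\qquad(y,z\in B). \tag{5.2}$$
Also $d\ell-A\to0$ in measure, so $J_\ell\ge c$ outside a set of measure $o(1)$. By (3.4),
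$$\|dF-w\,d\ell\|_{L^n(B)}\to0. \tag{5.3}$$

Let $U=\frac14B$. By (5.2), $\ell(\partial U)$ misses a fixed ball $D=B(0,c)\subset\mathbb R^n$. By (2.1), $\deg(0,\ell,U)\ge1$, so $D\subset\ell(U)$. We claim that this degree is $1$.

Take a triangulation of $\frac12\overline D$ with mesh $o(1)$, and send each vertex to one of its $\ell$-preimages in $U$. By (5.2) and linear local contractibility, this extends to a map $q:\frac12\overline D\to X$ such that $q\circ\ell$ moves points of $\overline U_1$ by $o(1)$. Here $U_1=U\cap\ell^{-1}(\frac12D)$. Thus $q\circ\ell$ is homotopic to the inclusion as a map $(\overline U_1,\partial U_1)\to(X,X\setminus\{0\})$. The degree of $\ell$ therefore divides $1$, which proves the claim.

By (3.5), (5.2) and the Arzelà–Ascoli argument, there is a continuous $\Gamma:D\to\mathbb R^n$ with $\Gamma(0)=0$ such that $F-\Gamma\circ\ell\to0$ uniformly on $U\cap\ell^{-1}(D)$. For $\zeta\in C_c^\infty(D)$, formula (2.1), Stokes' formula and (5.3) give
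$$-\int_D\Gamma_i\,\partial_j\zeta=-\lim\int_UF_i\,(\partial_j\zeta)(\ell)J_\ell=\begin{cases}\lim\int_U\zeta(\ell)\,wJ_\ell,&i=j,\\0,&i\ne j.\end{cases}$$
So the distributional derivative of $\Gamma$ is a scalar multiple of the identity. This forces $\Gamma(y)=hy$ for a constant $h$. By (3.1), (3.8) and doubling, $|h|\ge c$, with $c$ independent of $x$ and $Z$.

By (4.1) and (3.8), in the normalized scale,
$$|f-f(x)-h\ell|\le C\nu(Z')^{1/n}+o(1)\quad\text{on }\partial U_1.$$
For small $Z$, the right side is less than $|h\ell|$ there. Hence $|\deg(f(x),f,U_1)|=1$. Since all local indices are positive, $i(x,f)=1$. ∎

## 6. Proof of the main theorems

*Proof of Theorem 1.1.* Choose $Z$ so small that $C\varepsilon\le\eta$ in (4.1), and apply Propositions 4.1 and 5.1. ∎

*Proof of Theorem 1.2.* By (1.1) and (4.1), Proposition 5.2 applies with $L$ arbitrarily close to $1$. Hence the density exists at every point of finite order and is a positive integer.

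By Theorem 3.1, all points near $x_0$ have finite order. If $f$ is chosen with $L^{2n}<2$, then near $x_0$ we have
$$\Theta(\rho,x)=1\iff i(x,f)=1. \tag{6.1}$$
If $\Theta(\rho,x_0)<2$, Proposition 5.1 therefore gives a quasisymmetric chart.

Conversely, let $f$ be a quasisymmetric chart on a connected neighborhood of $x_0$. By [HKo98, Section 7] and [HKST01], $f\in W^{1,n}_{\rm loc}$ and $0<|df|^n\le K|J_f|$ almost everywhere. Formula (2.1) and the area formula show that $J_f$ has constant sign. After a reflection, $\rho=df$ is a frame. It has finite order by Remark 3.6, and density $1$ by Proposition 5.2. ∎

*Proof of Corollary 1.3.* The hypotheses give (1.1) with $a=|d\rho|$. The bound $|\rho|\ge1$ gives finite order everywhere. Apply Propositions 4.1 and 5.1. ∎

*Proof of Theorem 1.4.* Combine Proposition 5.4 with (6.1) and Theorem 1.2. ∎

*Proof of Theorem 1.5.* The differentials of oriented smooth charts form a cotangent structure of density $1$.

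Conversely, suppose that the manifold $Y$ has a cotangent structure with densities less than $2$. The matrices $g_{\alpha\beta}$ define a vector bundle $E$, and the frames define an $E$-valued 1-form $\rho$. Give $E$ a continuous inner product. By Theorem 1.1 and (6.1), $Y$ has a finite atlas of quasiconformal charts $f_i:U_i\to\mathbb R^n$, with continuous trivializations $e_i(y):\mathbb R^n\to E_y$, such that
$$|e_i\,df_i(\xi)-\rho(\xi)|\le\tfrac1{10}|\rho(\xi)|.$$
The transition maps have locally bounded derivatives, so this is a Lipschitz atlas.

Choose a continuous partition of unity $\{\chi_i\}$ subordinate to the $U_i$. Choose Lipschitz functions $\varphi_i$, compactly supported in $U_i$ and equal to $1$ near $\operatorname{spt}\chi_i$. Then $\Phi=(\varphi_i,\varphi_if_i)_i$ is a locally bi-Lipschitz embedding of $Y$ in some $\mathbb R^N$. Let $\mathrm{pr}_i$ be the projection to the block containing $\varphi_if_i$, and put
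$$\Pi_x=\sum_i\chi_i(x)e_i(x)\,\mathrm{pr}_i:\mathbb R^N\to E_x.$$
Near $x$ we have $\Pi_x\circ\Phi=\sum_i\chi_i(x)e_i(x)f_i$. In any of the charts $e_j(x)f_j$ at $x$, the derivative of this map is within $1/4$ of the identity on a small ball. Thus $\Pi_x$ maps a neighborhood of $\Phi(x)$ in $\Phi(Y)$ onto an open subset of $E_x$ by a bi-Lipschitz homeomorphism.

This says that the continuous field of $(N-n)$-planes $\ker\Pi_x$ is transverse to $\Phi(Y)$ in the sense of Whitehead. By [Whd61], a submanifold with such a field has a smooth structure compatible with its Lipschitz structure. This structure is also compatible with the original quasiconformal atlas. The last assertion of the theorem follows from Theorem 1.4. ∎

We finish with examples which show that the exponents are sharp.

**Example 6.1.** Near the origin of $\mathbb R^n$, let $\rho=w\,dx$ with $w=(|x|\log(1/|x|))^{-1}$. Then $\rho\in L^n$ has finite order, and (1.1) holds with $a=C/|x|$, which is in weak $L^n$. However, $w\notin L^p$ near the origin for any $p>n$. By higher integrability, no quasiregular map satisfies $|df|\approx w$ there. So Theorem 1.1 fails for this $a$.

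**Example 6.2.** Embed the Poincaré homology sphere $\Sigma$ smoothly in a unit sphere, and let $X=\{ty:t\ge0,\ y\in\Sigma\}$. This space is admissible with $n=4$, but it is not a manifold at the vertex. Choose a smooth coframe $\sigma_1,\sigma_2,\sigma_3$ on $\Sigma$ of total volume $2\pi^2$, and put
$$\rho=(dt,t\sigma_1,t\sigma_2,t\sigma_3).$$
Then $|\rho|\approx\det\rho\approx1$ and $|d\rho|\le C/t$. The density at the vertex is $1$. Also $\rho/|\rho|$ is homogeneous of degree zero and smooth away from the vertex, so it belongs to $H^{1,2}_\rho$. Thus Theorems 1.2 and 1.4 fail for $a$ in weak $L^n$.

Finally, as observed in [HKe11], the differential of the winding map $(r,\vartheta,z)\mapsto(r,2\vartheta,z)$ lies in $W^{1,s}_{\rm loc}$ for every $s<2$. Its density on the axis is $2$. Hence the exponent $2$ in Theorem 1.4 cannot be lowered.

## References

- [BMW23] G. Basso, D. Marti, S. Wenger, *Geometric and analytic structures on metric spaces homeomorphic to a manifold*, arXiv:2303.13490.
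- [BK02] M. Bonk, B. Kleiner, *Quasisymmetric parametrizations of two-dimensional metric spheres*, Invent. Math. 150 (2002).
- [BBM04] J. Bourgain, H. Brezis, P. Mironescu, *$H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg–Landau equation*, Publ. Math. IHÉS 99 (2004).
- [Br97] G. Bredon, *Sheaf Theory*, 2nd ed., Springer, 1997.
- [Ch99] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999).
- [DaS90] G. David, S. Semmes, *Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings*, in Analysis and Partial Differential Equations, Dekker, 1990.
- [DS89] S. Donaldson, D. Sullivan, *Quasiconformal 4-manifolds*, Acta Math. 163 (1989).
- [HaK00] P. Hajłasz, P. Koskela, *Sobolev met Poincaré*, Mem. Amer. Math. Soc. 145 (2000).
- [HKe11] J. Heinonen, S. Keith, *Flat forms, bi-Lipschitz parametrizations, and smoothability of manifolds*, Publ. Math. IHÉS 113 (2011).
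- [HKi00] J. Heinonen, T. Kilpeläinen, *BLD-mappings in $W^{2,2}$ are locally invertible*, Math. Ann. 318 (2000).
- [HKo98] J. Heinonen, P. Koskela, *Quasiconformal maps in metric spaces with controlled geometry*, Acta Math. 181 (1998).
- [HKST01] J. Heinonen, P. Koskela, N. Shanmugalingam, J. Tyson, *Sobolev classes of Banach space-valued functions and quasiconformal mappings*, J. Anal. Math. 85 (2001).
- [HKST15] J. Heinonen, P. Koskela, N. Shanmugalingam, J. Tyson, *Sobolev Spaces on Metric Measure Spaces*, Cambridge University Press, 2015.
- [HPR10] J. Heinonen, P. Pankka, K. Rajala, *Quasiconformal frames*, Arch. Ration. Mech. Anal. 196 (2010).
- [HR02] J. Heinonen, S. Rickman, *Geometric branched covers between generalized manifolds*, Duke Math. J. 113 (2002).
- [HS02] J. Heinonen, D. Sullivan, *On the locally branched Euclidean metric gauge*, Duke Math. J. 114 (2002).
- [HeS24] F. Hernandez, D. Spector, *Fractional integration and optimal estimates for elliptic systems*, Calc. Var. Partial Differential Equations 63 (2024).
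- [OZ08] J. Onninen, X. Zhong, *Mappings of finite distortion: a new proof for discreteness and openness*, Proc. Roy. Soc. Edinburgh Sect. A 138 (2008).
- [PR11] P. Pankka, K. Rajala, *Quasiconformal extension fields*, arXiv:1006.2259.
- [PRW14] C. Petit, K. Rajala, S. Wenger, *Wolfe's theorem for weakly differentiable cochains*, arXiv:1401.7956.
- [RW13] K. Rajala, S. Wenger, *An upper gradient approach to weakly differentiable cochains*, arXiv:1208.4350.
- [Ri93] S. Rickman, *Quasiregular Mappings*, Springer, 1993.
- [Se96a] S. Semmes, *Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincaré inequalities*, Selecta Math. 2 (1996).
- [Se96b] S. Semmes, *Good metric spaces without good parameterizations*, Rev. Mat. Iberoamericana 12 (1996).
- [ST89] J.-O. Strömberg, A. Torchinsky, *Weighted Hardy Spaces*, Lecture Notes in Math. 1381, Springer, 1989.
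- [Su95] D. Sullivan, *Exterior d, the local degree, and smoothability*, in Prospects in Topology, Princeton University Press, 1995.
- [Whd61] J. H. C. Whitehead, *Manifolds with transverse fields in Euclidean space*, Ann. of Math. 73 (1961).
- [Wh57] H. Whitney, *Geometric Integration Theory*, Princeton University Press, 1957.
- [Za05] A. Zatorska-Goldstein, *Very weak solutions of nonlinear subelliptic equations*, Ann. Acad. Sci. Fenn. Math. 30 (2005).
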